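\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\dd{\mathrm d}
\def\I{\mathcal I}
\def\({\left(}
\def\){\right)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\def\Tend#1#2{\mathop{\longrightarrow}\limits_{#1\rightarrow#2}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Loss of regularity beyond Lebeau's exponent]{Generic loss of
regularity beyond Lebeau's exponent for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

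\begin{abstract}
We study the defocusing Schr\"odinger equation with nonlinearity
$|\psi|^{2m}\psi$ on $\R^d$. For every supercritical $s>0$, we prove
instantaneous loss of regularity for the regularizations of all data in a
dense $G_\delta$ subset of $H^s$. For data of finite energy and $s\ge1$, no
regularization is needed. We also show that Lebeau's exponent is not the
true threshold in general: we lower it when $d\ge2$ and $s<\frac{m-2}{6m}$.
When $s<\frac{m-4}{6m}$, in any dimension, all Sobolev norms of positive
order inflate, which is optimal. The additional loss is caused by a thin,
fast sheet of small mass, which shifts the phase of the solution as it
crosses it. The proof is based on a two-phase WKB construction in Gevrey
classes.
\end{abstract}
\maketitle

\section{Introduction}

Let $d,m\ge1$ be integers. This paper concerns the Cauchy problem
\begin{equation}\label{eq:nls}
i\d_t\psi+\frac12\Delta\psi=|\psi|^{2m}\psi,\quad x\in\R^d,
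\qquad\psi_{\mid t=0}=f,
\end{equation}
with $f\in H^s(\R^d)$, in the supercritical range
\[
0<s<s_c=\frac d2-\frac1m.
\]
We ask how much regularity the solution can lose in an arbitrarily short
time. Our starting point is a theorem of Carles and Gassot
\cite[Theorem~1.2]{CG}. We extend its range, enlarge its set of data and,
for small $s$ and $m\ge 3$, lower its exponent.

\subsection{Context}

Christ, Colliander and Tao \cite{CCT} showed that data which are small in
$H^s$ may produce solutions which are large in $H^s$ after a very short
time. Following the work of Lebeau on the wave equation \cite{Lebeau}, it
was found that the solutions may even be large in $H^\si$ for every
\[
\si>I(s):=\frac{s}{1+m(s_c-s)}.
\]
This is due to Carles \cite{Ca} for $m=1$, and to Alazard and Carles
\cite{AC} in general; Thomann \cite{Th} gave an approach based on
analyticity. We call $I(s)$ Lebeau's exponent. It comes from a concentrated
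bubble, initially at rest, whose potential energy turns into kinetic energy.
It equals $1$ at
\[
s_{\rm sob}=\frac{dm}{2m+2},
\]
the exponent of the embedding $\dot H^{s_{\rm sob}}\hookrightarrow L^{2m+2}$.
At this point it cannot be improved, because the energy controls the
$\dot H^1$ norm.

A more rigid question is obtained by fixing $f$ and regularizing it. Fix
$\iota\in\mathcal C_c^\infty(\R^d)$ of integral one, let
$\iota_h=h^{-d}\iota(\cdot/h)$, and denote by $\psi^h$ the solution with
datum $\iota_h\ast f$. Norm inflation along such families, for a dense
``pathological'' set of data, was discovered by Sun and Tzvetkov \cite{ST}
for wave equations, and obtained by Camps and Gassot \cite{CaGa} for
Schr\"odinger equations. Carles and Gassot \cite{CG} combined it with the
loss of regularity. They proved that if $s\le2$, then for $f$ in a dense
subset of $H^s$ there are $h_k,t_k\to0$ such that $\psi^{h_k}(t_k)$ is
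unbounded in $H^\si$ for all $\si>I(s)$. Their solutions may be weak ones,
and they obtain a $G_\delta$ set under an assumption of global
well-posedness for smooth data.

We know of one situation where $I(s)$ has been beaten. For the four pairs
$(d,m)=(5,4),(6,2),(8,1),(9,1)$, the solutions of Merle, Rapha\"el,
Rodnianski and Szeftel \cite{MRRS} blow up in some $H^{\si_0}$ with
$1<\si_0<s_c$. Rescaling them improves on $I(s)$ near the zero datum, when
$s$ is close to $s_c$. The recent self-similar blow-up of \cite{BCGS} takes
place in the critical norm. For \emph{negative} $s$, an infinite loss is
known \cite{CDS12,CK}; it results from a transfer from high to low
frequencies.

\subsection{Main results}

Set $\gamma_0=3ms+2-\frac m2$, and
\begin{equation}\label{eq:J}
J(s)=\frac{\gamma s}{\gamma+m(s_c-s)},\qquad
\gamma=\begin{cases}
0&\text{if }s<\frac{m-4}{6m},\\[2pt]
\gamma_0&\text{if }d\ge2\text{ and }\frac{m-4}{6m}\le s<\frac{m-2}{6m},\\[2pt]
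1&\text{otherwise.}
\end{cases}
\end{equation}
In the first case $\gamma_0<0$ and $J(s)=0$. In the second case
$0\le\gamma_0<1$ and $J(s)<I(s)$. In the third case $J(s)=I(s)$. We say that
a solution is \emph{smooth} on $[0,t]$ if it belongs to
$\mathcal C([0,t];H^\infty)$.

\begin{theorem}[Loss of regularity around every datum]\label{thm:near}
Let $0<s<s_c$ and $f\in H^s(\R^d)$. There are
$f_k\in\mathcal C_c^\infty(\R^d)$ and positive times $t_k\to0$ such that the
solution $\psi_k$ with datum $f_k$ is smooth on $[0,t_k]$, and
\[
\|f_k-f\|_{H^s}\Tend k\infty0,\qquad
\|\psi_k(t_k)\|_{H^\si}\Tend k\infty+\infty\quad\text{for all }\si>J(s).
\]
\end{theorem}

The main result is the corresponding statement for regularized data.

\begin{theorem}[Generic loss of regularity]\label{thm:main}
Let $0<s<s_c$. For every $f$ in a dense $G_\delta$ subset of $H^s(\R^d)$,
there are positive $h_k,t_k\to0$ such that $\psi^{h_k}$ is smooth on
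$[0,t_k]$, and
\[
\|\psi^{h_k}(t_k)\|_{H^\si}\Tend k\infty+\infty
\quad\text{for all }\si>J(s).
\]
In particular, if $s<\frac{m-4}{6m}$, this holds for all $\si>0$.
\end{theorem}

Since the $L^2$ norm is conserved, the last assertion is optimal. In that
range, the regularized solutions lose all information on the phase of the
datum.

\begin{theorem}[Instantaneous change of phase]\label{thm:phase}
Let $m\ge5$ and $0<s<\frac{m-4}{6m}$. For every $f$ in a dense $G_\delta$
subset of $H^s(\R^d)$, and every measurable $\theta:\R^d\to\R$, there are
positive $h_k,t_k\to0$ such that $\psi^{h_k}$ is smooth on $[0,t_k]$, and
\[
\|\psi^{h_k}(t_k)-e^{i\theta}f\|_{L^2}\Tend k\infty0.
\]
\end{theorem}

The choice $\theta=\pi$ shows that for generic $f$, the family $(\psi^h)$
has no limit in $\mathcal C([0,\tau];\mathcal D'(\R^d))$ as $h\to0$, for any
$\tau>0$.

When $f\in H^1\cap L^{2m+2}$, solutions can be defined without
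regularization. We call \emph{energy solution} a weakly continuous map
$\psi:[0,\infty)\to H^1\cap L^{2m+2}$ which solves \eqref{eq:nls} in the
sense of distributions and satisfies $\mathcal H(\psi(t))\le\mathcal H(f)$
for all $t\ge0$, where
\[
\mathcal H(f)=\|f\|_{L^2}^2+\frac12\|\nabla f\|_{L^2}^2
+\frac1{m+1}\|f\|_{L^{2m+2}}^{2m+2}.
\]
Such solutions exist \cite{GV}; we do not assume that they are unique. The
next statement concerns a single datum, as does Lebeau's theorem for the
wave equation. Norms are allowed to be infinite.

\begin{theorem}[Loss of regularity without regularization]\label{thm:fixed}
Let $1\le s<s_c$. For every $f$ in a dense $G_\delta$ subset of
$H^s\cap L^{2m+2}$, there are positive $t_k\to0$ such that every energy
solution with datum $f$ satisfies
\[
\|\psi(t_k)\|_{H^\si}\Tend k\infty+\infty
\quad\text{for all }\si>\max(1,I(s)).
\]
\end{theorem}

For $s\ge s_{\rm sob}$, the space of data is simply $H^s$. For
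$s\le s_{\rm sob}$, the range is $\si>1$, which is optimal.

\begin{remark}
Theorem~\ref{thm:main} gives the exact threshold when $J(s)=0$, and when
$s=s_{\rm sob}<s_c$. We do not determine it in the other cases. In
particular, for $m\le2$ or $s\ge\frac16$, our exponent is still $I(s)$. The
improvement over \cite{CG} then lies in the range of $s$, the genericity,
the smoothness of the solutions, and Theorem~\ref{thm:fixed}.
\end{remark}

\subsection{Scheme of the proof}

Let $T$ be large, and ignore arbitrarily small powers of $T$. We add to a
smooth datum $g$ a sheet orthogonal to $e_1$, of unit area, with
\[
\text{thickness }T^{-1},\qquad\text{amplitude }T^{2/m},\qquad
\text{velocity }T^3e_1.
\]
Its $H^s$ norm is of order $T^{2/m-1/2+3s}=T^{\gamma_0/m}$, which is small
if $s<\frac{m-4}{6m}$. Its pressure makes it spread at speed $T^2$, so it
keeps its shape during the time $T^{-3}$ needed to cross the support of $g$.
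It acts on $g$ as a potential of size $T^4$, which stays at each point for a
time $T^{-4}$. The phase of $g$ is therefore shifted by a quantity of order
one, and finitely many sheets produce any given shift, approximately. If
$s$ is slightly larger, we replace the target $g$ by a bubble, and we
modulate the sheet in a transverse direction. The phase shift then
oscillates faster than the phase which the bubble would create by itself.
The rotation of a low mode by a large high mode was used in \cite{CCTper} to
prove instability on the circle in negative Sobolev spaces. Here, the
thinness of the sheet is what allows $s>0$.

The difficulty is that the crossing lasts $T$ times the nonlinear time scale
of the sheet, so that Gronwall's lemma costs a factor $e^{CT}$. As in the
one-phase analytic WKB method of G\'erard \cite{Ge} and Thomann \cite{Th},
we compensate for it by an exponentially small source term. After the
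rescaling of Section~\ref{sec:semi}, we have to justify two-phase weakly
nonlinear geometric optics, known on bounded time intervals \cite{CDS10}, up
to times almost of order $\eps^{-1/2}$. This is done in
Section~\ref{sec:wkb}. Like Grenier \cite{Gr}, we let phases and complex
amplitudes depend on $\eps$. Gevrey regularity allows compact supports, and
the background $g$ is simply part of one amplitude; this is why no upper
bound such as $s\le2$ appears. Theorem~\ref{thm:near} is proved in
Section~\ref{sec:loss}. In Section~\ref{sec:baire} we deduce the other
theorems, using the Baire argument of \cite{ST,CaGa} and the weak-strong
stability principle of Struwe \cite{St}.

\section{Initial data and semiclassical form}\label{sec:semi}

\subsection{Preliminaries}

We write $x=(x_1,x')$ and fix $q=\lfloor d/2\rfloor+1$. We use the standard
Cauchy theory in the algebra $H^q$: a solution exists as long as its $H^q$
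norm stays bounded, and it keeps the Sobolev regularity of its datum. For
each $t>0$, the data whose solution exists on $[0,t]$ form an open subset of
$H^q$, on which $f\mapsto\psi(t)\in H^q$ is continuous. We also use that
each norm $\|\cdot\|_{H^\si}$, $\si>0$, is lower semicontinuous on $L^2$.

For $\delta>0$, let $\mathcal G^\delta$ be the Gevrey class of functions
$g\in\mathcal C_c^\infty$ such that, for some $C$,
\[
\|\d^\beta g\|_{L^\infty}\le C^{|\beta|+1}(|\beta|!)^{1+\delta}
\quad\text{for all }\beta.
\]
It contains cutoff functions, and is stable under multiplication by a
function which is real analytic near the support. It is dense in $H^s$.
Since $s<d/2$, its elements which vanish near the origin are dense as well.

\subsection{Rescaling}

Fix $0<\delta<\frac1{10}$. The large parameter is $T$, and we set
\begin{equation}\label{eq:param}
\eps=T^{-2-20\delta}.
\end{equation}
Given a length $\ell\in(0,1]$, we write
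\begin{equation}\label{eq:scaling}
\psi(t,x)=B\,u\(B^{2m}t,\frac x\ell\),\qquad B=(\eps\ell^2)^{-\frac1{2m}}.
\end{equation}
Then \eqref{eq:nls} becomes
\begin{equation}\label{eq:semi}
i\d_tu+\frac\eps2\Delta u=F(u),\qquad F(u)=|u|^{2m}u.
\end{equation}
The time $T$ for $u$ corresponds to the time $t_T=T\eps\ell^2\le1/T$ for
$\psi$, and
\begin{equation}\label{eq:normscaling}
\|\psi(t_T)\|_{\dot H^\si}=B\ell^{d/2-\si}\|u(T)\|_{\dot H^\si}.
\end{equation}
All our data have the form
\begin{equation}\label{eq:data}
u(0,x)=\alpha_0(x)+\alpha_1(x)e^{ix_1/\eps}.
\end{equation}
The profiles $\alpha_j$, and a number $\nu\in(0,1]$, depend on $T$. We
assume that for some $M\ge1$ independent of $T$, the sets
$\Gamma_j=\supp\alpha_j$ are disjoint and contained in $\{|x|\le T^M\}$, and
that
\begin{equation}\label{eq:gevrey}
\nu^{-1}\|\d^\beta\alpha_0\|_{L^\infty}+\|\d^\beta\alpha_1\|_{L^\infty}
\le M^{|\beta|+1}(|\beta|!)^{1+\delta}\quad\text{for all }\beta.
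\end{equation}
Implicit constants never depend on $T$, and $o(1)$ refers to $T\to\infty$.

\begin{proposition}[Two-phase approximation]\label{prop:wkb}
Under these assumptions, for $T$ large, the solution of \eqref{eq:semi} with
datum \eqref{eq:data} is smooth on $[0,T]$. There are a smooth real function
$\varphi$, and a function $w_T$ with $\|w_T\|_{L^2\cap L^\infty}\le e^{-T}$,
such that, pointwise,
\begin{equation}\label{eq:approx}
\left|u(T)-\alpha_0e^{i\varphi}\right|\lesssim
T^{-6\delta}\nu\,\mathbf 1_{\Gamma_0}+\mathbf 1_{\Gamma_1+Te_1}+|w_T|.
\end{equation}
Moreover, the following holds uniformly in $x$.
\begin{enumerate}
\item[(i)] If $\alpha_1=0$, then
$T^{-1}\nabla\varphi=-\nabla|\alpha_0|^{2m}+o(1)$.
\item[(ii)] If $T\nu^{2m}\to0$, and every line parallel to $e_1$ meets
$\Gamma_1$ in a set of length at most $M$, then
\[
\varphi(x)=-(m+1)\int_0^T|\alpha_1(x-te_1)|^{2m}\dd t+o(1).
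\]
\end{enumerate}
\end{proposition}

\section{Analysis of two-phase waves}\label{sec:wkb}

This section contains the proof of Proposition~\ref{prop:wkb}.

\subsection{Equations for the amplitudes and the phases}

We look for an approximate solution in the form of a finite sum
\begin{equation}\label{eq:ansatz}
u_{\rm app}=\sum_{n\in\Z}a_ne^{i\Theta_n},\qquad
\Theta_n=\frac n\eps\(x_1-\frac t2\)+\phi_n,\qquad
\phi_n=(1-n)\phi_0+n\phi_1,
\end{equation}
with $\phi_0,\phi_1$ real. As $\Theta_n$ is affine in $n$, we have
$F(u_{\rm app})=\sum F_ne^{i\Theta_n}$, where
\[
F_n=\sum_{n_1-n_2+\dots+n_{2m+1}=n}a_{n_1}\bar a_{n_2}\cdots a_{n_{2m+1}}.
\]
Throughout this section, $j\in\{0,1\}$. We split $F_j=W_ja_j+R_j$, where
$R_j$ collects the monomials with at least one index outside $\{0,1\}$, and
\begin{equation}\label{eq:W}
W_j=\sum_{p=0}^m\binom mp\binom{m+1}p|a_{1-j}|^{2p}|a_j|^{2m-2p}.
\end{equation}
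Let $X_n=\d_t+n\d_1$. A direct computation gives
\[
i\d_tu_{\rm app}+\frac\eps2\Delta u_{\rm app}-F(u_{\rm app})
=\sum_nE_ne^{i\Theta_n},\qquad
E_n=P_n-F_n-\frac{n(n-1)}{2\eps}a_n,
\]
with
\begin{align*}
P_n&=iX_na_n+Q_n-\(X_n\phi_n+\frac\eps2|\nabla\phi_n|^2\)a_n,\\
Q_n&=\frac\eps2\Delta a_n+i\eps\nabla\phi_n\cdot\nabla a_n
+\frac{i\eps}2a_n\Delta\phi_n.
\end{align*}
The inverse of $X_j$ with zero initial value is
\[
\I_jf(t,x)=\int_0^tf\(t',x-j(t-t')e_1\)\dd t'.
\]
Let $a_j^0(t,x)=\alpha_j(x-jte_1)$, and let $S_j\subset[0,T]\times\R^d$ be
the set where $x-jte_1\in\Gamma_j$.

Denote by $\mathcal Y$ the real vector space of families
$Y=((a_n)_{n\in\Z},\phi_0,\phi_1)$ in $\mathcal C_c^\infty([0,T]\times\R^d)$
such that only finitely many $a_n$ are nonzero, the $\phi_j$ are real and
vanish at $t=0$, and
\[
\supp a_j\subset S_j,\qquad\supp a_n\subset S_0\cap S_1\quad(n\ne0,1).
\]
We define $\widetilde Y=\mathcal T(Y)$ by
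\begin{equation}\label{eq:map}
\left\{\begin{aligned}
\tilde\phi_j&=-\I_j\(W_j+\frac\eps2|\nabla\phi_j|^2\),\\
\tilde a_j&=a_j^0+i\,\I_j(Q_j-R_j),\\
\tilde a_n&=\frac{2\eps}{n(n-1)}(P_n-F_n),\qquad n\ne0,1.
\end{aligned}\right.
\end{equation}
Outside $S_{1-j}$, only $a_j$ can be nonzero. Hence $R_0$, $R_1$ and the
$F_n$ with $n\ne0,1$ are supported in $S_0\cap S_1$. Since $\I_j$ preserves
the property of being supported in $S_j$, the map $\mathcal T$ sends
$\mathcal Y$ to itself. By construction,
\begin{equation}\label{eq:residual}
\begin{aligned}
E_j&=iX_j(a_j-\tilde a_j)-a_jX_j(\phi_j-\tilde\phi_j),\\
E_n&=\frac{n(n-1)}{2\eps}(\tilde a_n-a_n),\qquad n\ne0,1.
\end{aligned}
\end{equation}
We therefore need an approximate fixed point of $\mathcal T$. This map loses
two derivatives, and we shall iterate it slightly more than $T$ times.

\subsection{Truncated analytic norms}

Set
\begin{gather*}
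N=\lceil T^{1+\delta}\rceil,\qquad K=2N+q+3,\qquad r=T^{-3\delta},\\
L=T^{1+4\delta},\qquad\eta=\eps^{1/2}L=T^{-6\delta}.
\end{gather*}
For $T$ large,
\begin{equation}\label{eq:sizes}
Kr\le T,\qquad \frac Tr\le\frac Kr\le3L,\qquad MrK^\delta\le\frac12.
\end{equation}
For $f$ smooth on $[0,T]\times\R^d$ and $0\le k\le K$, let
\[
[f]_p=\max_{|\beta|=p}\ \sup_{t,x}\ \(re^{-t/T}\)^p|\d_{t,x}^\beta f(t,x)|,
\qquad\|f\|_k=\sum_{p=0}^k\frac{[f]_p}{p!}.
\]
A radius which decreases in time is the classical device from the proofs of
the Cauchy--Kovalevskaya theorem (see \cite{Na}). Its effect here is that a
derivative and a time integral together cost only one factor $L$.

\begin{lemma}[Calculus of the norms]\label{lem:norms}
Let $1\le k\le K$, and let $\d$ be one of $\d_t,\d_1,\dots,\d_d$. With
absolute constants,
\begin{gather}
\|fg\|_k\le\|f\|_k\|g\|_k,\qquad
\|\d g\|_{k-1}+\|\I_jg\|_k\lesssim L\|g\|_k,\label{eq:basic}\\
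\|\I_j(f\,\d g)\|_{k-1}\lesssim L\|f\|_k\|g\|_k,\qquad
\|\d\,\I_jg\|_{k-1}\lesssim L\|g\|_k.\label{eq:gain}
\end{gather}
\end{lemma}

\begin{proof}
The Leibniz formula gives $[fg]_p\le\sum_l\binom pl[f]_l[g]_{p-l}$, hence the
product estimate. We also have $[\d g]_p\le\frac er[g]_{p+1}$, so
$\|\d g\|_{k-1}\le\frac{eK}r\|g\|_k$.

Introduce the weaker norm $\|H\|'_k=\sum_{p\le k}[H]_p/(p+1)!$. The same two
inequalities yield
\begin{equation}\label{eq:weak}
\|f\,\d g\|'_{k-1}\le\|f\|_{k-1}\|\d g\|'_{k-1}\le\frac er\|f\|_k\|g\|_k.
\end{equation}
The operator $\I_j$ commutes with space derivatives, and
$\d_t\I_jH=H-j\I_j\d_1H$. By induction,
\[
\d_t^a\d_x^\beta\I_jH=\sum_{l=0}^{a-1}(-j\d_1)^l\d_t^{a-1-l}\d_x^\beta H
+\I_j\((-j\d_1)^a\d_x^\beta H\).
\]
Since $\int_0^te^{-p(t-t')/T}\dd t'\le2T/(p+1)$, it follows that
\[
[\I_jH]_p\le pr[H]_{p-1}+\frac{2T}{p+1}[H]_p,
\]
the first term being absent for $p=0$. Dividing by $p!$ and summing, we get
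\[
\|\I_jH\|_k\le(Kr+2T)\|H\|'_k\le3T\|H\|'_k,\qquad0\le k\le K.
\]
This completes the proof of \eqref{eq:basic}. Together with \eqref{eq:weak}
and \eqref{eq:sizes}, it gives the first estimate in \eqref{eq:gain}. The
second one follows from the case $f=1$ and the formulas for $\d\,\I_j$.
\end{proof}

\subsection{Construction of the approximate solution}

We equip $\mathcal Y$ with the norms
\[
\tn Y_k=\frac{\|a_0\|_k}\nu+\|a_1\|_k
+\frac1{\nu\eps^{1/2}}\sum_{n\ne0,1}\langle n\rangle^{q+2}\|a_n\|_k
+\eps^{1/2}\sum_{j=0,1}\|\nabla_{t,x}\phi_j\|_k,
\]
where $\langle n\rangle=1+|n|$. Let $Y^0$ be the family whose only nonzero
entries are $a_0^0$ and $a_1^0$. By \eqref{eq:gevrey}, \eqref{eq:sizes} and
the bound $p!\le K^p$ for $p\le K$,
\[
\tn{Y^0}_K\le2M\sum_{p\le K}(MrK^\delta)^p\le4M.
\]

\begin{lemma}[Contraction with loss of two derivatives]\label{lem:contr}
There is $C=C(d,m,M)$ such that for $2\le k\le K$ and
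$\tn Y_k,\tn{Y'}_k\le5M$,
\[
\tn{\mathcal T(Y)-Y^0}_{k-2}\le C\eta,\qquad
\tn{\mathcal T(Y)-\mathcal T(Y')}_{k-2}\le C\eta\,\tn{Y-Y'}_k.
\]
\end{lemma}

\begin{proof}
We have $\|\nabla_{t,x}\phi_n\|_k\lesssim\langle n\rangle\eps^{-1/2}$ for all
$n$. We examine the three lines of \eqref{eq:map}, using that $\ell^1(\Z)$
with the weight $\langle n\rangle^{q+2}$ is a convolution algebra.

\smallbreak
$\bullet$ Both $W_j$ and $\eps|\nabla\phi_j|^2$ are bounded in the norm
$\|\cdot\|_k$. By \eqref{eq:gain},
\[
\eps^{1/2}\|\nabla_{t,x}\tilde\phi_j\|_{k-1}\lesssim\eps^{1/2}L=\eta.
\]

$\bullet$ Write $\Delta=\diver\nabla$ in $Q_j$. By \eqref{eq:gain} and then
\eqref{eq:basic},
\[
\|\I_jQ_j\|_{k-2}\lesssim\eps L\|\nabla a_j\|_{k-1}
+\eps L\|\nabla\phi_j\|_k\|a_j\|_k\lesssim(\eta^2+\eta)\|a_j\|_k.
\]
Each monomial of $R_j$ has an index outside $\{0,1\}$, so
$\|\I_jR_j\|_k\lesssim L\nu\eps^{1/2}=\eta\nu$. Therefore
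\[
\nu^{-1}\|\tilde a_0-a_0^0\|_{k-2}+\|\tilde a_1-a_1^0\|_{k-2}\lesssim\eta.
\]

$\bullet$ Let $n\ne0,1$. By \eqref{eq:basic}, and since $L\le\eps^{-1/2}$,
\[
\|P_n\|_{k-2}\lesssim
\(|n|L+\eps L^2+|n|\eps^{1/2}L+n^2\eps^{-1/2}+n^2\)\|a_n\|_k
\lesssim\frac{n^2}{\eps^{1/2}}\|a_n\|_k.
\]
Each monomial of $F_n$ has an index different from $1$, so
$\sum_{n\ne0,1}\langle n\rangle^{q+2}\|F_n\|_k\lesssim\nu$. As
$n(n-1)\ge n^2/2$, we obtain
\[
\frac1{\nu\eps^{1/2}}\sum_{n\ne0,1}\langle n\rangle^{q+2}\|\tilde a_n\|_{k-2}
\lesssim\eps^{1/2}\le\eta.
\]

This proves the first estimate. Now $\mathcal T(Y)-Y^0$ is a finite sum of
real-multilinear expressions in $Y$, of degree between $1$ and $2m+1$, and in
the bounds above each factor was estimated separately by $\tn Y_k$. Replacing
one factor at a time by $Y-Y'$ gives the second estimate.
\end{proof}

Take $T$ so large that $C\eta\le\frac12$, and let $Y^{l+1}=\mathcal T(Y^l)$.
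By induction, for $0\le l\le N$,
\[
\tn{Y^l-Y^0}_{K-2l}\le C\eta,\qquad\tn{Y^{l+1}-Y^l}_{K-2l-2}\le2^{-l}.
\]
From now on $Y=Y^N$, $\widetilde Y=Y^{N+1}$, and $u_{\rm app}$ is given by
\eqref{eq:ansatz}. Thus
\begin{equation}\label{eq:Y}
\tn{Y-Y^0}_{q+1}\lesssim\eta,\qquad\tn{Y-\widetilde Y}_{q+1}\le2^{-N}.
\end{equation}
Since $\Gamma_0\cap\Gamma_1=\emptyset$, the $a_n$ with $n\ne0,1$ vanish at
$t=0$. Hence $u_{\rm app}(0)=u(0)$.

\subsection{Error estimate}

Let $\|f\|_{H^q_\eps}^2=\sum_{|\beta|\le q}\|(\eps\d_x)^\beta f\|_{L^2}^2$.
As $\eps\le r$, the first bound in \eqref{eq:Y} gives, for $|\beta|\le q$,
\begin{equation}\label{eq:Linfty}
|(\eps\d_x)^\beta e^{i\Theta_n}|\lesssim\langle n\rangle^q,\qquad
|(\eps\d_x)^\beta u_{\rm app}|\lesssim1.
\end{equation}
By \eqref{eq:residual} and the second bound in \eqref{eq:Y}, we have
$\sum_n\langle n\rangle^q\|E_n\|_q\le T^C2^{-N}$. All the $E_n$ are supported
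in $\{|x|\le T^M+T\}$. With another constant $C$, we deduce
\[
\sup_{0\le t\le T}\Big\|\sum_nE_ne^{i\Theta_n}\Big\|_{H^q_\eps}\le T^C2^{-N}.
\]
Let $w=u-u_{\rm app}$. By scaling,
\[
\|f\|_{L^\infty}\lesssim\eps^{-d/2}\|f\|_{H^q_\eps},\qquad
\|fg\|_{H^q_\eps}\lesssim\eps^{-d/2}\|f\|_{H^q_\eps}\|g\|_{H^q_\eps}.
\]
Expanding the polynomial $F$ and using \eqref{eq:Linfty}, we find
\[
\|F(u_{\rm app}+w)-F(u_{\rm app})\|_{H^q_\eps}\lesssim
\(1+\eps^{-d/2}\|w\|_{H^q_\eps}\)^{2m}\|w\|_{H^q_\eps}.
\]
The linear group is unitary on $H^q_\eps$, and $w(0)=0$. As long as $t\le T$
and $\|w\|_{H^q_\eps}\le\eps^{d/2}$, Gronwall's lemma gives
\[
\|w(t)\|_{H^q_\eps}\le e^{CT}T^{C+1}2^{-N}\le e^{-2T}
\]
for $T$ large, because $N\ge T^{1+\delta}$. By a continuity argument, $u$ is
smooth on $[0,T]$, and $w_T=w(T)$ satisfies the announced bound. We set
$\varphi=\phi_0(T)$. By \eqref{eq:Y} and the support conditions,
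\[
|a_0-\alpha_0|\lesssim\eta\nu\mathbf 1_{S_0},\qquad
\sum_{n\ne0}|a_n|\lesssim\mathbf 1_{S_1},
\]
and \eqref{eq:approx} follows.

\subsection{Computation of the phase}

Suppose that $\alpha_1=0$. Then $a_1=0$ and $W_0=|a_0|^{2m}$, so
\eqref{eq:Y} yields
\[
\Big\|W_0+\frac\eps2|\nabla\phi_0|^2-|\alpha_0|^{2m}\Big\|_1\lesssim\eta.
\]
In view of \eqref{eq:map} and \eqref{eq:Y},
\[
\left|\nabla\phi_0(T)+T\nabla|\alpha_0|^{2m}\right|
\lesssim T\eta/r+\eps^{-1/2}2^{-N}=o(T).
\]
This is (i).

Under the assumptions of (ii), we have $\nu\to0$. By \eqref{eq:W} and
\eqref{eq:Y},
\[
\left|W_0-(m+1)|a_1^0|^{2m}\right|\lesssim(\eta+\nu^2)\mathbf 1_{S_1}+\nu^{2m},
\qquad|\nabla W_0|\lesssim r^{-1}\(\mathbf 1_{S_1}+\nu^{2m}\).
\]
Moreover $\int_0^T\mathbf 1_{S_1}(t,x)\dd t\le M$ for all $x$. Hence
$\Phi=\I_0W_0$ satisfies
\[
\Phi(T,x)=(m+1)\int_0^T|\alpha_1(x-te_1)|^{2m}\dd t+o(1),\qquad
|\nabla\Phi|\lesssim r^{-1}.
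\]
It remains to see that $\zeta=\phi_0+\Phi$ is small. This function is real,
smooth and compactly supported, it vanishes at $t=0$, and
\[
\d_t\zeta=-\frac\eps2|\nabla\zeta-\nabla\Phi|^2+\d_t(\phi_0-\tilde\phi_0).
\]
So there is a constant $C$ such that $|\d_t\zeta|<C\eps r^{-2}$ wherever
$\nabla\zeta=0$. Consequently, neither of the functions
$\pm\zeta-C\eps r^{-2}t$ has a positive maximum on $[0,T]\times\R^d$. Thus
$|\zeta|\le C\eps r^{-2}T=o(1)$. This proves (ii), and completes the proof of
Proposition~\ref{prop:wkb}.

\section{Loss of regularity around a given datum}\label{sec:loss}

For $\si>0$ and $n\ge1$, let $\mathcal A(\si,n)$ be the set of
$f\in\mathcal C_c^\infty$ for which there is $t\in(0,1/n)$ such that the
solution of \eqref{eq:nls} is smooth on $[0,t]$ and
$\|\psi(t)\|_{H^\si}>n$. We prove that
\begin{equation}\label{eq:dense}
\mathcal A(\si,n)\text{ is dense in }H^s\text{ for all }\si>J(s)
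\text{ and }n\ge1.
\end{equation}
Theorem~\ref{thm:near} follows by choosing $f_k\in\mathcal A(J(s)+1/k,k)$
within distance $1/k$ of $f$.

\subsection{A lower bound for Sobolev norms}

\begin{lemma}[Sign changes]\label{lem:lower}
Let $p\ge\si>0$ with $p$ an integer, $y\in\R^d\setminus\{0\}$, $A>0$, and let
$\Omega\subset\R^d$ be measurable. Assume that $v\in H^\infty$ satisfies
\[
|v(x)|\ge A,\qquad|v(x+ly)-(-1)^lv(x)|\le A/2,
\qquad x\in\Omega,\quad1\le l\le p.
\]
Then $\|v\|_{\dot H^\si}\ge\frac12A|\Omega|^{1/2}|y|^{-\si}$.
\end{lemma}

\begin{proof}
The function $\sum_l\binom pl(-1)^lv(\cdot+ly)$ has modulus at least
$2^{p-1}A$ on $\Omega$. It is obtained from $v$ by the Fourier multiplier
$(1-e^{iy\cdot\xi})^p$, whose modulus is at most $2^p|y|^\si|\xi|^\si$.
\end{proof}

In the next two subsections, $\lambda>0$ is a parameter, and
$g\in\mathcal G^\delta$ vanishes near the origin. We construct data
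$f_T\in\mathcal C_c^\infty$ whose solutions are smooth on $[0,t_T]$ and
satisfy
\begin{equation}\label{eq:two}
\|f_T-g\|_{H^s}\lesssim T^{\frac\kappa m-\lambda(s_c-s)},\qquad
\|\psi(t_T)\|_{\dot H^\si}\gtrsim
T^{\frac\kappa m-\lambda s_c+(1+\lambda)\si},
\end{equation}
for a number $\kappa>0$ which depends on the construction but not on
$\lambda$.

\subsection{A bubble at rest}\label{sec:bubble}

This is the mechanism of \cite{Ca,AC,Th}. Let $\alpha\in\mathcal G^\delta$ be
equal to $(1+x_1)^{1/(2m)}$ on $\{|x|\le\frac12\}$, and take
\[
\ell=T^{-\lambda},\qquad\nu=1,\qquad
\alpha_0(x)=\alpha(x)+B^{-1}g(\ell x),\qquad\alpha_1=0.
\]
Proposition~\ref{prop:wkb} applies, since $B\ge1\ge\ell$. The datum is
$f_T=g+B\alpha(\cdot/\ell)$, so
\[
\|f_T-g\|_{H^s}\lesssim B\ell^{d/2-s}=T^{(1+10\delta)/m}\ell^{s_c-s}.
\]
By (i), $\d_1\varphi=-T(1+o(1))$ on $\{|x|\le\frac12\}$. Let $y=\pi e_1/T$.
For each fixed $l$, \eqref{eq:approx} gives
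$u(T,x+ly)=(-1)^lu(T,x)+o(1)$ uniformly on $\Omega=\{|x|\le\frac14\}$, where
$|u(T)|\ge\frac12$. Lemma~\ref{lem:lower} yields
$\|u(T)\|_{\dot H^\si}\gtrsim T^\si$. In view of \eqref{eq:normscaling}, we
obtain \eqref{eq:two} for all $\si>0$, with $\kappa=1+10\delta$.

\subsection{A sheet crossing a bubble}\label{sec:sheet}

Assume that $d\ge2$ and $0\le\gamma_0<1$. In particular $6ms<m-2$. Set
\begin{equation}\label{eq:kappa}
\kappa=\gamma_0+10\delta(1+2ms),
\end{equation}
and
\[
h=T^{-\lambda},\qquad\ell=\frac hT,\qquad\nu=T^{-\frac12+(3+20\delta)s}.
\]
For $\delta$ small, $\nu\le1$ and $T\nu^{2m}=T^{1-m+6ms+40\delta ms}\to0$.
Also,
\begin{equation}\label{eq:Bnu}
B\nu=T^{\kappa/m}h^{-1/m}\ge1.
\end{equation}
Fix a real function $b\in\mathcal G^\delta(\R)$ with
\begin{equation}\label{eq:b}
\supp b\subset[-1,1],\qquad(m+1)\int_\R b^{2m}=1.
\end{equation}
Let $\chi\in\mathcal G^\delta(\R^d)$ be supported in $\{|x|\le\frac14\}$ and
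equal to $1$ on $\{|x|\le\frac18\}$. We take
\begin{align*}
\alpha_0(x)&=\nu\chi(x/T)+B^{-1}g(\ell x),\\
\alpha_1(x)&=b\(x_1+\tfrac T2\)\chi(0,x'/T)
\(2+\tfrac\pi2\cos x_2\)^{\frac1{2m}}.
\end{align*}
The supports are disjoint for $T$ large, because $h\to0$ and $g$ vanishes
near the origin. Thanks to \eqref{eq:Bnu}, all the assumptions of
Proposition~\ref{prop:wkb}(ii) are met.

In the original variables, $f_T-g$ is the sum of a bubble and a sheet. The
bubble $B\nu\chi(\cdot/h)$ has $H^s$ norm $\mathcal O(B\nu h^{d/2-s})$. The
sheet has $L^2$ norm $\mathcal O(Bh^{d/2}T^{-1/2})$, and one derivative costs
a factor $(\eps\ell)^{-1}=T^{3+20\delta}/h$. By interpolation, its $H^s$ norm
is bounded by a multiple of
\begin{equation}\label{eq:sheet}
Bh^{d/2-s}\,T^{-\frac12+(3+20\delta)s}=T^{\kappa/m}h^{s_c-s},
\end{equation}
which is again $B\nu h^{d/2-s}$. This is the first estimate in
\eqref{eq:two}.

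At time $T$ the sheet lies in $\{x_1\ge T/2-1\}$. Uniformly for
$|x|\le T/8$, Proposition~\ref{prop:wkb} and \eqref{eq:b} give
\[
u(T,x)=\nu\exp\(-2i-i\tfrac\pi2\cos x_2\)+o(\nu).
\]
Let $y=\pi e_2$ and $\Omega=\{|x|\le T/10,\ \cos x_2\ge\frac9{10}\}$. Then
$|\Omega|\gtrsim T^d$, and on $\Omega$,
\[
|u(T,x+y)+u(T,x)|\le\nu\left|1+e^{i\pi\cos x_2}\right|+o(\nu)
\le\(\tfrac\pi{10}+o(1)\)\nu.
\]
Lemma~\ref{lem:lower}, with $p=1$ and $A=\frac9{10}\nu$, shows that
$\|u(T)\|_{\dot H^\si}\gtrsim\nu T^{d/2}$ for $0<\si\le1$. By
\eqref{eq:normscaling} and \eqref{eq:Bnu},
\[
\|\psi(t_T)\|_{\dot H^\si}\gtrsim B\nu h^{d/2}\ell^{-\si}
=T^{\kappa/m}h^{s_c}(T/h)^\si.
\]
So \eqref{eq:two} holds for $0<\si\le1$, with $\kappa$ given by
\eqref{eq:kappa}.

\subsection{Sheets crossing the datum}

\begin{proposition}[Prescribing the phase]\label{prop:phase}
Let $0<s<\frac{m-4}{6m}$, $f\in H^s(\R^d)$, and let $\theta:\R^d\to\R$ be
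measurable. There are $f_k\in\mathcal C_c^\infty$ and positive $t_k\to0$ such
that the corresponding solutions are smooth on $[0,t_k]$, and
\[
\|f_k-f\|_{H^s}+\|\psi_k(t_k)-e^{i\theta}f\|_{L^2}\Tend k\infty0.
\]
\end{proposition}

\begin{proof}
Here $\gamma_0<0$. Fix $\delta$ such that the number $\kappa$ in
\eqref{eq:kappa} is negative. By density and a diagonal argument, we may
assume that $f=g\in\mathcal G^\delta$, with $\supp g\subset\{|x|\le D/4\}$
for some $D\ge1$. Polynomials are dense for convergence in measure on this
ball, so we may also assume that $\theta$ is a real polynomial.

Consider a subdivision $-D/4=c_0<c_1<\dots<c_p=D/4$. Set
$\theta_l(x')=\theta(c_l,x')$ for $1\le l\le p$, and $\theta_{p+1}=0$. Let
$\chi\in\mathcal G^\delta(\R^{d-1})$ be real and equal to $1$ on
$\{|x'|\le D\}$. For a large enough integer $n_0$, the functions
\[
\chi_l=\chi\cdot\(2\pi n_0+\theta_{l+1}-\theta_l\)^{\frac1{2m}},
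\qquad1\le l\le p,
\]
belong to $\mathcal G^\delta(\R^{d-1})$. If $d=1$, we take $\chi=1$, and the
$\chi_l$ are constants. We choose $\ell=D/T$, $\nu=1/B$, and
\[
\alpha_0(x)=B^{-1}g(\ell x),\qquad
\alpha_1(x)=\sum_{l=1}^pb\(x_1+T-\frac{c_l}\ell\)\chi_l(\ell x'),
\]
with $b$ as in \eqref{eq:b}. In the original variables, the $l$-th sheet has
thickness at most $2\ell$. It starts at $x_1=c_l-D\le-3D/4$, and is at
$x_1=c_l$ at time $t_T$. For $T$ large, the sheets are initially disjoint
from one another and from $\supp g$. Since $T\nu^{2m}=t_T\to0$,
Proposition~\ref{prop:wkb}(ii) applies.

The computation \eqref{eq:sheet}, with $h=D$, gives
$\|f_T-g\|_{H^s}\lesssim T^{\kappa/m}\to0$. After the rescaling
\eqref{eq:scaling}, the three terms on the right of \eqref{eq:approx} have
$L^2$ norms $\mathcal O(T^{-6\delta})$, $\mathcal O(BT^{-1/2})$ and
$\mathcal O(Be^{-T})$. They tend to zero, as $BT^{-1/2}\lesssim T^{\kappa/m}$.
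Next, let $x\in\supp g$ with $c_{l-1}<x_1<c_l$. The sheets which have crossed
$x$ are those of index $l'\ge l$, so by (ii),
\[
\varphi(x/\ell)\Tend T\infty-\sum_{l'=l}^p\chi_{l'}(x')^{2m}
\equiv\theta(c_l,x')\pmod{2\pi}.
\]
By dominated convergence, $\psi(t_T)$ converges in $L^2$ to
\[
g(x)\sum_{l=1}^pe^{i\theta(c_l,x')}\mathbf 1_{\{c_{l-1}<x_1<c_l\}}.
\]
As the mesh of the subdivision goes to zero, this function tends to
$e^{i\theta}g$ in $L^2$. A diagonal argument ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:near}}

We prove \eqref{eq:dense}. Consider the first case of \eqref{eq:J}, and let
$f\in H^s\setminus\{0\}$ and $\si>0$. For $|\xi|$ large, we have
$\|e^{i\xi\cdot x}f\|_{H^\si}>n$. Apply Proposition~\ref{prop:phase} with
$\theta=\xi\cdot x$. By lower semicontinuity, $f_k\in\mathcal A(\si,n)$ for
$k$ large, and \eqref{eq:dense} follows.

In the second case we use Section~\ref{sec:sheet}. There $J(s)<s<1$, and
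since $\mathcal A(\si,n)$ increases with $\si$, we may assume $\si\le1$. In
the third case we use Section~\ref{sec:bubble}. In both cases
$\kappa\to\gamma$ as $\delta\to0$. Choose
\[
\lambda=\frac{\kappa+\delta}{m(s_c-s)}>0.
\]
The two exponents in \eqref{eq:two} become
\[
-\frac\delta m\qquad\text{and}\qquad
-\frac\delta m+(1+\lambda)\(\si-\frac{\lambda s}{1+\lambda}\).
\]
As $\delta\to0$, we have $\lambda s/(1+\lambda)\to J(s)<\si$. We can thus fix
$\delta$ such that the second exponent is positive. Then $f_T\to g$ in $H^s$,
and $f_T\in\mathcal A(\si,n)$ for $T$ large. The admissible functions $g$ are
dense in $H^s$, so \eqref{eq:dense} is proved.

\section{Pathological sets and conclusion}\label{sec:baire}

\subsection{Regularized data}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\si_n=J(s)+1/n$. Denote by $\mathcal U_n$ the set of $f\in H^s$ for
which there are $h,t\in(0,1/n)$ such that $\psi^h$ is smooth on $[0,t]$ and
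\begin{equation}\label{eq:Un}
\|\psi^h(t)\|_{H^{\si_n}}>n.
\end{equation}
For fixed $h$, the map $f\mapsto\iota_h\ast f$ takes its values in
$H^\infty$ and is continuous from $H^s$ to $H^q$. Condition \eqref{eq:Un} is
open with respect to $\psi^h(t)\in L^2$. By the Cauchy theory in $H^q$, the
set $\mathcal U_n$ is open. If $f\in\mathcal A(\si_n,n)$, then
$\iota_h\ast f\to f$ in $H^q$ as $h\to0$, and the same argument shows that
$f\in\mathcal U_n$. By \eqref{eq:dense}, $\mathcal U_n$ is dense. By Baire's
theorem, $\bigcap_n\mathcal U_n$ is a dense $G_\delta$ set, and its elements
have the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
For a polynomial $P$ with rational coefficients, define $\mathcal U_{n,P}$ in
the same way as $\mathcal U_n$, with \eqref{eq:Un} replaced by
\[
\|\psi^h(t)-e^{iP}f\|_{L^2}<1/n.
\]
As above, this set is open. For any $f\in H^s$, it contains the data $f_k$
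given by Proposition~\ref{prop:phase} with $\theta=P$, for $k$ large. So it
is dense. Let $f$ belong to all the sets $\mathcal U_{n,P}$. For every
measurable $\theta$, the function $e^{i\theta}f$ is a limit in $L^2$ of
functions $e^{iP}f$, and the result follows.
\end{proof}

\subsection{Modulated energy estimate}

The next lemma is a case of the stability principle of \cite{St}. We include
the short proof. Let
$\mathcal D(w)=\|w\|_{H^1}^2+\|w\|_{L^{2m+2}}^{2m+2}$.

\begin{lemma}[Weak-strong stability]\label{lem:ws}
Let $v$ be a smooth solution of the equation in \eqref{eq:nls} on $[0,\tau]$.
There is $C$, depending on $v$ and $\tau$, such that every energy solution
$\psi$ satisfies
\[
\mathcal D(\psi(t)-v(t))\le C\,\mathcal D(\psi(0)-v(0)),\qquad0\le t\le\tau.
\]
\end{lemma}

\begin{proof}
Let $w=\psi-v$ and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. The
function $z=\d_tv-iv$ solves the linearized equation
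$i\d_tz+\frac12\Delta z=F'(v)z$. The differential of $\mathcal H$ at $v$ is
$2\langle iz,\cdot\rangle$. Consider
\[
\mathcal M(t)=\mathcal H(\psi(t))-\mathcal H(v(t))-2\langle iz(t),w(t)\rangle.
\]
The remainder in the first order Taylor expansion of $|\cdot|^{2m+2}$ at $v$
lies between $c|w|^{2m+2}$ and $C(|w|^2+|w|^{2m+2})$, by uniform convexity
and because $v$ is bounded. Hence $\mathcal M$ is comparable to
$\mathcal D(w)$. The real-linear map $F'(v)$ is symmetric, so testing the
equation for $w$ against $z$ gives
\[
\frac{\dd}{\dd t}\langle iz,w\rangle
=-\langle z,F(v+w)-F(v)-F'(v)w\rangle.
\]
The modulus of the right hand side is at most
$C\int(|w|^2+|w|^{2m+1})\lesssim\mathcal D(w)$. Since $\mathcal H(v)$ is
constant and $\mathcal H(\psi(t))\le\mathcal H(\psi(0))$, we get
$\mathcal M(t)\le\mathcal M(0)+C\int_0^t\mathcal M$. Gronwall's lemma
concludes the proof.
\end{proof}

In particular, the smooth solutions in Theorems~\ref{thm:near}--\ref{thm:phase}
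coincide on $[0,t_k]$ with every energy solution having the same datum.

\subsection{Data without regularization}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $Z=H^s\cap L^{2m+2}$ and $s'=\max(s,s_{\rm sob})$. As $s_c>1$ and
$(m+1)s_{\rm sob}=ms_c+1$, we have $1<s'<s_c$. The embedding
$H^{s'}\hookrightarrow Z$ is continuous with dense range, and
$J(s')=I(s')=\max(1,I(s))$. Let $\si_n=J(s')+1/n$. By \eqref{eq:dense},
applied with $s'$, the set $\mathcal A(\si_n,n)$ is dense in $Z$.

Let $g\in\mathcal A(\si_n,n)$. Its solution $v$ is smooth up to some time
$t_g\in(0,1/n)$ at which $\|v(t_g)\|_{H^{\si_n}}>n$. By Lemma~\ref{lem:ws}
and lower semicontinuity, $g$ has an open neighborhood in $Z$ such that all
energy solutions with data in this neighborhood satisfy
$\|\psi(t_g)\|_{H^{\si_n}}>n$. Let $\mathcal V_n$ be the union of these
neighborhoods. It is open and dense in $Z$. If $f$ belongs to the dense
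$G_\delta$ set $\bigcap_n\mathcal V_n$, then for each $n$ there is
$t_n\in(0,1/n)$ such that $\|\psi(t_n)\|_{H^{\si_n}}>n$ for every energy
solution with datum $f$. This proves the theorem.
\end{proof}

\end{document}
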